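\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,enumitem,fullpage,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{ques}[thm]{Question}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\QQbar}{\overline{\bbQ}}
\newcommand{\FFbar}{\overline{\mathbb{F}}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\mah}{\mathfrak{m}}
\numberwithin{equation}{section}

\title{Integral points on dynamical modular curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
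\subjclass[2020]{Primary 37P15, 37P35; Secondary 11G30, 11G50}
\keywords{Arithmetic dynamics, uniform boundedness, dynamical modular curve, integral points}

\begin{document}

\begin{abstract}
Let $K$ be a number field of degree $d\ge2$ and let $c\in\calO_K$. We prove that a $K$-rational preperiodic point of $x^2+c$ has preperiod $O(\log d)$, and that its cycle meets only $O(\log^2 d)$ Galois orbits over $\bbQ(c)$. The constants are absolute and no parameter is excluded. In particular, finite orbits have length $O(\log^2 d)$ if $K=\bbQ(c)$ or if $K$ is an $S_d$-field. The previous general bound for the period was linear in $d$, and no bound below $\log_2 d$ is possible. For every $d$, we also find the portraits that occur for infinitely many integral parameters over fields of degree at most $d$.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field of degree $d$, let $c\in K$, and put $f_c(x):=x^2+c$. A point $\alpha$ is {\bf preperiodic} for $f_c$ if its forward orbit is finite. The orbit then consists of $\ell\ge0$ nonperiodic points followed by a cycle of length $n\ge1$; we call $\ell$ the {\bf preperiod} and $n$ the {\bf period} of $\alpha$. The preperiodic points in $K$, with an arrow from each one to its image, form the {\bf portrait} $G(f_c,K)$. The following is the quadratic case of the uniform boundedness conjecture.

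\begin{conj}[Morton--Silverman \cite{MS}]\label{conj:ubc}
The number of vertices of $G(f_c,K)$ is bounded in terms of $d$ alone.
\end{conj}

This is open even for $K=\bbQ$. Looper \cite{Looper} derived uniform boundedness for polynomials over a number field from a generalization of the $abc$ conjecture, and Doyle and Poonen \cite{DP} showed that it is enough to bound the periods. Zhang \cite{Zhang} recently proved uniform boundedness over each number field for $x^D+c$ with $D\ge4$, but not for $D=2$.

\subsection{Preperiodic portraits for quadratic polynomials}

The portraits that occur for infinitely many parameters were found by Faber \cite{Faber} for $d=1$, by Doyle and Krumm \cite{DK} for $d=2$, and by Doyle and Galarraga \cite{DG} for $d=3$. These results, like the gonality theorems of \cite{DP,JX}, concern infinite families of points on dynamical modular curves. They allow finitely many exceptional points on each curve, so they do not limit the periods that can occur in degree $d$.

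This article treats the exceptional points as well, in all degrees, when $c$ is an algebraic integer, so that $f_c$ has good reduction everywhere. In this case Conjecture~\ref{conj:ubc} is known, and the problem is the dependence on $d$. Reduction modulo $2$ gives $n\le2d$ (Lemma~\ref{lem:reduction}). Benedetto \cite{Benedetto} bounds the number of preperiodic points by $O(d\log 2d)$, in parallel with the bound of Hindry and Silverman \cite{HS} for elliptic curves with everywhere good reduction. On the other hand, the period-$n$ dynatomic curve has degree about $2^n$, so one expects $n$ to be of size $\log d$. As far as we know, no bound sublinear in $d$ has been proved for general integral $c$, even when $K=\bbQ(c)$.

\subsection{Periods and fields of definition}

One source of long cycles must be allowed for. If $c=0$ and $\alpha$ is a primitive $3^k$th root of unity, then $n=[\bbQ(\alpha):\bbQ]$, and the Galois group rotates the cycle. We show that, up to a power of $\log d$, such rotations account for all long cycles.

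Let $e$ be the number of $\Gal(\QQbar/\bbQ(c))$-orbits that meet the cycle of $\alpha$. The map $f_c$ permutes these orbits cyclically. Hence, if $\beta$ lies on the cycle, then $\beta\mapsto f_c^e(\beta)$ defines an automorphism of $\bbQ(c,\beta)$ over $\bbQ(c)$, of order $n/e$.

\begin{thm}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $K$ be a number field of degree $d$, let $c\in\calO_K$, and let $\alpha\in K$ be preperiodic for $f_c$. Then
\[
\ell\le C\log 2d \qquad\text{and}\qquad e\le C(\log 2d)^2.
\]
Thus $n\le Cr(\log 2d)^2$, where $r$ is the degree of a cyclic extension $K_2/K_1$ with $\bbQ(c)\subseteq K_1\subseteq K_2\subseteq K$.
\end{thm}

\begin{cor}\label{cor:main}
In Theorem~\ref{thm:main}, suppose that $K=\bbQ(c)$, or that no subfield of $K$ has a nontrivial automorphism. Then $n\le C(\log 2d)^2$.
\end{cor}

The second condition holds when $d\ge3$ and the Galois closure of $K$ has group $S_d$. The first is the degree-$d$ version of being ``strictly cubic'' in the sense of \cite[\S7]{DG}. An integral point of period $n$ whose field is generated by $c$ therefore has degree at least $\frac12\exp\sqrt{n/C}$.

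The bound for $\ell$ has the correct order, as $c=0$ and roots of unity of $2$-power order show. The bound for $e$ is within one factor of $\log d$ of the truth, since for each $n$ there is an algebraic integer $c$ of degree at most $2^{n-1}$ for which $0$ has period $n$.

Theorem~\ref{thm:main} combines two statements that also allow denominators. We write $h$ for the absolute logarithmic Weil height.

\begin{thm}\label{thm:small}
Let $[K:\bbQ]=d$, let $c\in K$ be integral at all primes above $2$, and let $\alpha\in K$ be preperiodic for $f_c$. Then, for an absolute constant $C$,
\[
\ell\le\log_2 d+h(c)+3\qquad\text{and}\qquad e\le C\,(1+h(c))\log 2d .
\]
\end{thm}

\begin{thm}\label{thm:large}
In the setting of Theorem~\ref{thm:small}, suppose that the denominator of $c$ is divisible by fewer than $s$ rational primes. There is an absolute constant $C$ such that $h(c)\ge Cs\log 2sd$ implies $\ell+n\le\log_2(sd)+6$.
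\end{thm}

For parameters of bounded height, Theorem~\ref{thm:small} gives the optimal order $\log d$.

\subsection{Portraits realized infinitely often}

For integral parameters, the classification problem of \cite{Faber,DK,DG} has a closed answer for fields of degree at most $d$. Generic quadratic portraits, and the explicit integer $\nu(\calP)$, are defined in Section~\ref{sec:general}.

\begin{thm}\label{thm:portraits}
For $d\ge1$ and a nonempty portrait $\calP$, the following are equivalent:
\begin{enumerate}[label=\rm(\alph*)]
\item For infinitely many algebraic integers $c$, there is a number field $K\ni c$ of degree at most $d$ with $G(f_c,K)\cong\calP$.
\item The portrait $\calP$ is generic quadratic and $\nu(\calP)\le2d$.
\end{enumerate}
\end{thm}

This is much easier than Theorem~\ref{thm:main}. It shows that the largest period occurring in an infinite integral family is $\log_2d+O(1)$.

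\subsection{Miscellaneous remarks}

We do not prove Conjecture~\ref{conj:ubc}. Our estimates say nothing about parameters that are nonintegral above $2$, and they bound the length of each orbit rather than the number of cycles.

The main observation is that the $e$ Galois orbits meeting a cycle occupy the same $2$-adic discs on the dynatomic curve. We exploit this with the $p$-adic determinant method of Heath-Brown \cite{HB}, and with a resultant argument modeled on Dobrowolski's use of Frobenius \cite{Dobrowolski}. The basis of Section~\ref{sec:basis} and its use in Vandermonde determinants go back to Benedetto \cite{Benedetto} and Baker \cite{Baker}. Theorems~\ref{thm:large} and~\ref{thm:portraits} rest on Runge's method \cite{Bombieri}, which Levin \cite{Levin} applied to iterated preimages. Bilu and Parent \cite{BP} likewise combine Runge's method with a separate estimate for points of small height, on classical modular curves.

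Throughout, $C$ denotes a positive absolute constant that may change from line to line.

\subsection*{Outline of the paper}

Section~\ref{sec:DMC} recalls the dynamical modular curves and their expansions at infinity. Section~\ref{sec:tools} contains estimates for polynomials in two variables. We prove Theorem~\ref{thm:small} in Section~\ref{sec:small}, Theorems~\ref{thm:large} and~\ref{thm:main} in Section~\ref{sec:large}, and Theorem~\ref{thm:portraits} in Section~\ref{sec:portraits}.

\section{Dynamical modular curves}\label{sec:DMC}

We use $t$ for the parameter as an indeterminate. Put $x_j:=f_t^j(x)\in\bbZ[t,x]$, and write $A\circ f$ for $A(t,x^2+t)$.

\subsection{Dynatomic polynomials}

For $n,\ell\ge1$ let
\[
\Phi_{0,n}:=\prod_{k\mid n}(x_k-x)^{\mu(n/k)},\qquad
\Phi_{\ell,n}:=\frac{\Phi_{0,n}(t,x_\ell)}{\Phi_{0,n}(t,x_{\ell-1})}.
\]
These lie in $\bbZ[t,x]$ and are monic in $x$, of degrees $D_1(n):=\sum_{k\mid n}\mu(n/k)2^k\ge2^{n-1}$ and $2^{\ell-1}D_1(n)$, respectively. Bousch \cite{Bousch} proved that they are all irreducible over $\bbC$; see also \cite[Theorem 2.1]{DP}.

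\begin{lem}\label{lem:dynatomic}
Let $A\in\bbZ[t,x]$ be irreducible, and suppose that it has a root in $\overline{\bbQ(t)}$ which is preperiodic for $f_t$. If $A(c,\alpha)=0$, then $\alpha$ is preperiodic for $f_c$, and $2^{\ell+n-2}\le\deg_xA$.
\end{lem}

\begin{proof}
If the root has preperiod $\ell'$ and period $n'$, then $A=\pm\Phi_{\ell',n'}$. This divides $x_{\ell'+n'}-x_{\ell'}$, so $\ell\le\ell'$ and $n\mid n'$.
\end{proof}

\subsection{Expansions at infinity}

Let $\Omega$ be $\bbC$, or $\QQbar_p$, or an algebraic closure of $\bbQ(\!(z)\!)$, with its usual absolute value. The standard escape estimate says that a point $\alpha\in\Omega$ with bounded $f_c$-orbit satisfies
\begin{equation}\label{eq:escape}
|\alpha|\le\lambda\max(1,|c|)^{1/2},
\end{equation}
where $\lambda=2$ if $\Omega=\bbC$ and $\lambda=1$ otherwise.

Let $\varphi(X):=\sqrt{1+4X}\in1+X\bbZ[[X]]$. For $\epsilon=(\epsilon_0,\ldots,\epsilon_{T-1})\in\{\pm1\}^T$ define $y_j^\epsilon\in\bbZ[[z]]$ by
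\[
y_T^\epsilon:=0,\qquad y_j^\epsilon:=\epsilon_j\,\varphi(z\,y_{j+1}^\epsilon)\quad(0\le j<T).
\]
By descending induction, each $y_j^\epsilon$ is holomorphic and bounded by $2$ on the complex disc $|z|\le1/16$.

\begin{lem}\label{lem:cusp}
Let $\alpha\in\Omega$ be preperiodic for $f_c$, where $c=-(4z_0)^{-2}$. Assume that $|z_0|\le1/16$ if $\Omega=\bbC$, and that $|z_0|<1=|2|$ otherwise. For each $T$ there is $\epsilon\in\{\pm1\}^T$ such that
\[
\bigl|4z_0f_c^j(\alpha)-y_j^\epsilon(z_0)\bigr|\le\lambda\,|4z_0|^{T-j}\qquad(0\le j\le T).
\]
\end{lem}

\begin{proof}
Put $\eta_j:=4z_0f_c^j(\alpha)$. Then $|\eta_j|\le\lambda$ by \eqref{eq:escape}, and $\eta_j^2=1+4z_0\eta_{j+1}$. So $\eta_j=\epsilon_j\varphi(z_0\eta_{j+1})$ for suitable signs. The function $\varphi$ is $|4|$-Lipschitz on $|X|\le1/8$ in the complex case, and on $|X|<1$ in the other cases. The claim follows by descending induction on $j$.
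\end{proof}

\subsection{General dynamical modular curves}\label{sec:general}

This subsection is used only for Theorem~\ref{thm:portraits}. Following \cite{DK,DG}, we call a portrait {\bf generic quadratic} if every in-degree is $0$ or $2$, the number $r_n$ of $n$-cycles is at most $D_1(n)/n$, and $r_1\ne1$. For such a portrait, the tuples consisting of a parameter $c$ and an embedding of $\calP$ into the preperiodic points of $f_c$ form a curve over $\bbQ$. Its smooth projective model $X_1(\calP)$ is geometrically irreducible \cite{Doyle}. Counting embeddings for general $c$ shows that the function $c$ on $X_1(\calP)$ has degree
\[
\nu(\calP):=2^{a}\prod_{n\ge1}\ \prod_{i=0}^{r_n-1}\bigl(D_1(n)-in\bigr),
\]
where $2a$ is the number of vertices of preperiod at least $2$. For a single cycle, the next lemma is due to Morton \cite{Morton}.

\begin{lem}\label{lem:poles}
If $\calP$ is nonempty, then $c$ has exactly $\nu(\calP)/2$ poles on $X_1(\calP)$, all of them rational. The coordinate of any vertex has a simple pole at each of them and no other pole.
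\end{lem}

\begin{proof}
Put $t=-(4z)^{-2}$ and let $T\to\infty$ in Lemma~\ref{lem:cusp}. Every preperiodic point of $f_t$ then lies in $\bbQ(\!(z)\!)$ and has a simple pole. Hence every place above $t=\infty$ has residue field $\bbQ$ and ramification index $2$. There are no other poles because preperiodic points are integral over $\bbQ[t]$.
\end{proof}

\section{Useful tools for plane curves}\label{sec:tools}

\subsection{Background}

Put $\QQbar_\infty:=\bbC$. We use the product formula as a sum over all $p\le\infty$ and all embeddings of a number field into $\QQbar_p$. We also need a form of Siegel's lemma that does not involve the discriminant.

\begin{thm}[Bombieri--Vaaler; {\cite[Theorem 2.9.19]{BG}}]\label{thm:siegel}
Consider $M$ linear forms in $N>dM$ variables, with coefficients in a number field of degree $d$, each of absolute logarithmic projective height at most $\tau$. They have a common zero in $\bbZ^N\smallsetminus\{0\}$ whose coordinates have absolute value at most
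\[
\exp\Bigl(\frac{dM}{N-dM}\bigl(\tau+\tfrac12\log N\bigr)\Bigr).
\]
\end{thm}

\subsection{A basis adapted to the dynamics}\label{sec:basis}

For an integer $i=\sum_{j\in J}2^j\ge0$, put $b_i:=\prod_{j\in J}x_j$. This is monic of degree $i$ in $x$, so the products $t^ab_i$ form a $\bbZ$-basis of $\bbZ[t,x]$. Let $\|F\|$ be the largest absolute value of a coefficient of $F$ in this basis. For $m\ge1$, let $V_m$ be the $\bbZ$-span of the $m2^m$ elements
\[
t^ab_i\qquad(0\le a<m,\ 0\le i<2^m).
\]
These have exponentially large degree in $x$, but they are small at preperiodic points. Indeed, if $g$ is one of them and $\alpha$ has bounded orbit, then \eqref{eq:escape} gives
\begin{equation}\label{eq:monomial}
|g(c,\alpha)|\le\lambda^m\max(1,|c|)^{3m/2}.
\end{equation}

Give $t^ab_i$ the {\bf weight} $2a+|J|$, and give a polynomial the largest weight among its terms. Repeated use of $x_j^2=x_{j+1}-t$ shows that the weight of a product is at most the sum of the weights. Elements of $V_m$ have weight at most $3m-2$.

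For a finite Galois-stable set $Z\subset\QQbar^2$, let $\rho_Z(m)$ be the rank of the matrix of values of the basis of $V_m$ on $Z$. The next lemma says that if these ranks are small, then most of $Z$ lies on a curve of small degree.

\begin{lem}\label{lem:zero}
Suppose that $|Z|\le2^m$ and that a nonzero $F\in V_m$ vanishes on $Z$. Then $F$ has a divisor $B\in\bbZ[t,x]$, all of whose irreducible factors involve $x$, such that
\[
m\deg_xB\le\rho_Z(m)\qquad\text{and}\qquad\#\{P\in Z:B(P)\ne0\}\le\rho_Z(2m).
\]
\end{lem}

\begin{proof}
Put $N:=2^m$. Let $I\subseteq V_m\otimes\bbQ$ be the subspace vanishing on $Z$. Since $Z$ is Galois-stable, $I$ has codimension $\rho_Z(m)$. Let $B$ be the greatest common divisor of $I$ in $\bbQ(t)[x]$, scaled to be primitive over $\bbZ[t]$, and put $E:=\deg_xB$. By Gauss's lemma, $B$ divides $F$ in $\bbZ[t,x]$.

The multiples of $B$ of degree less than $N$ form a $\bbQ(t)$-space of dimension $N-E$. They are therefore determined by some $N-E$ of their coordinates in the basis $(b_i)$. For an element of $I$, each coordinate is a polynomial in $t$ of degree less than $m$. So $\dim I\le m(N-E)$, which is the first inequality.

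Next let $\calM$ be the $\bbQ[t]$-module of multiples of $B$ in $\bbQ[t,x]$ of $x$-degree less than $2N$, and let $\calN\subseteq\calM$ be the submodule vanishing on $Z$. Using the basis $(b_i)$, we regard their elements as polynomials in $t$ with coefficients in $\bbQ^{2N}$. The words \emph{$t$-degree} and \emph{leading vector} refer to this description.

Choose $G\in I$ with $\gcd(F,G)=B$ in $\bbQ(t)[x]$; this only requires avoiding finitely many proper subspaces of $I$. The products $b_iF$ and $b_iG$ of $x$-degree less than $2N$ lie in $\calN$, and by the Euclidean algorithm they span $\calM\otimes\bbQ(t)$. They have weight at most $4m-1$, hence $t$-degree less than $2m$.

Among all bases of $\calM\otimes\bbQ(t)$ made of elements of $\calN$ of $t$-degree less than $2m$, choose one with the least sum of $t$-degrees. Its leading vectors are independent, since a relation would let us lower one of the degrees. Elements with independent leading vectors are independent over $\bbQ(t)$, so the leading vector of every element of $\calM$ is a combination of these. We can therefore reduce any element of $\calM$ modulo $\calN$ to one of $t$-degree less than $2m$, and such an element lies in $V_{2m}\otimes\bbQ$.

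Finally, since $2N-E\ge N\ge|Z|$, the elements of $\calM\otimes\QQbar$ take arbitrary values on the points of $Z$ where $B\ne0$. The same is then true of $V_{2m}\otimes\QQbar$, which gives the second inequality.
\end{proof}

\subsection{Resultants}

For $t\in\bbC$ with $|t|=1$, let $g_t\ge0$ be the Green's function of the filled Julia set of $f_t$, and let $\mu_t$ be its equilibrium measure. We have
\[
g_t(f_t(\xi))=2g_t(\xi),\qquad g_t(\xi)=\int\log|\xi-x|\,d\mu_t(x).
\]
As $\mu_t$ is supported in $|x|\le2$, it follows that $|\xi|\le2+\exp g_t(\xi)\le3\exp g_t(\xi)$.

For a nonzero $A\in\bbZ[t,x]$, with leading coefficient $a(t)$ and roots $\xi_i(t)$ as a polynomial in $x$, define the {\bf Mahler measure}
\[
\mah(A):=\int_{|t|=1}\Bigl(\log|a(t)|+\sum_ig_t(\xi_i(t))\Bigr)=\int_{|t|=1}\int\log|A(t,x)|\,d\mu_t(x),
\]
where the circle has total mass $1$. On $\bbZ[t]$ this is the usual logarithmic Mahler measure. The first expression shows that
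\[
\mah(A)\ge0,\qquad\mah(AB)=\mah(A)+\mah(B),\qquad\mah(A\circ f)=\mah(A).
\]
The second expression and \eqref{eq:monomial} then show that
\begin{equation}\label{eq:mahler}
\mah(A)\le\log\|F\|+3m\log2\qquad\text{if $A$ divides a nonzero $F\in V_m$.}
\end{equation}

\begin{lem}\label{lem:resultant}
Let $A,B\in\bbZ[t,x]$ be irreducible, with $x$-degrees between $1$ and $N$ and Mahler measures at most $\tau$. If $A\nmid B\circ f$, then $R:=\Res_x(A,B\circ f)\in\bbZ[t]$ is nonzero, and
\[
\mah(R)\le CN(\tau+\log2N).
\]
\end{lem}

\begin{proof}
First let $Q\in\bbZ[t,x]$ be separable in $x$, of degree $k$. For $|t|=1$ and $i<k$, the polynomial $b_i$ has at most $\log_2k$ factors $x_j$, so
\[
|b_i(t,\xi)|\le k^2\exp\bigl((k-1)g_t(\xi)\bigr).
\]
The Vandermonde determinant of the roots $\xi_j$ of $Q$ equals $\det(b_i(t,\xi_j))_{0\le i,j<k}$. Hadamard's inequality therefore gives
\[
\mah(\disc_xQ)\le(2k-2)\,\mah(Q)+5k\log k.
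\]

Now $B\circ f$ is primitive over $\bbZ[t]$, and each of its irreducible factors $B'$ has $x$-degree at least $\deg_xB$. So there are at most two such factors, counted with multiplicity. For each of them, $\Res_x(A,B')^2$ divides $\disc_x(AB')\ne0$ in $\bbZ[t]$. Apply the last inequality to $Q=AB'$, for which $k\le3N$ and $\mah(Q)\le2\tau$.
\end{proof}

\section{Parameters of small height}\label{sec:small}

In this section we prove Theorem~\ref{thm:small}. Fix an embedding $\QQbar\subset\QQbar_2$. Let $\calO$ be the ring of integers of $\QQbar_2$, and let $v$ be the valuation with $v(2)=1$.

\subsection{Periodic points modulo $2$}

\begin{lem}\label{lem:reduction}
Let $c\in\calO$. Reduction is a bijection from the periodic points of $f_c$ to $\FFbar_2$. If $c$ and a periodic point lie in an extension of $\bbQ_2$ of degree at most $d$, then the period is at most $2d$.
\end{lem}

\begin{proof}
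On a field with $2^k$ elements that contains the residue of $c$, the $k$th iterate of the reduced map is translation by the trace of that residue. Hence the $2k$th iterate is the identity. Moreover $f_c^n(x)-x$ is monic, with derivative congruent to $-1$ modulo $2$. Both claims now follow from Hensel's lemma.
\end{proof}

Let $\Pi$ be the set of pairs $(c,\alpha)\in\calO^2$ with $\alpha$ periodic for $f_c$, and let $f$ act on $\Pi$ through the second coordinate. We use the coordinates
\[
w:=2x,\qquad u:=x^2+t-x,
\]
which satisfy
\begin{equation}\label{eq:uw}
w\circ f=w+2u,\qquad u\circ f=u(u+w),\qquad4t=4u+2w-w^2.
\end{equation}
The {\bf class} of $P\in\Pi$ is the residue of $u(P)$ in $\FFbar_2$. By \eqref{eq:uw}, applying $f$ squares the class. By Lemma~\ref{lem:reduction}, every class occurs above every $c\in\calO$.

A nonzero $A\in\bbZ[t,x]$ is a polynomial in $w$ and $u$ over $\bbZ[\frac12]$. Let $\gamma(A)$ be the least integer with $2^{\gamma(A)}A\in\bbZ[w,u]$. Gauss's lemma gives $\gamma(AB)=\gamma(A)+\gamma(B)$, and $\gamma(A)\ge0$ unless $A$ is divisible by $2$. Since $2x_j$ and $4t$ lie in $\bbZ[w,u]$, we have $\gamma\le3m$ on $V_m$.

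\begin{lem}\label{lem:disc}
Given finitely many points of $\Pi$ of the same class, there are a finite extension $L/\bbQ_2$ and a series $\psi\in\calO_L[[w]]$ such that each of the points satisfies $u=\psi(w)$. Consequently, if a nonzero $A\in\bbZ[t,x]$ vanishes at $k$ distinct points of one class, then $v(A(P))\ge k-\gamma(A)$ for every $P\in\Pi$ of that class.
\end{lem}

\begin{proof}
Let $n$ be a common multiple of the periods, and let $L$ contain the coordinates of the points. The points are zeros of $u\circ f^n-u\in\bbZ[w,u]$, which is congruent to $u^{2^n}-u$ modulo $(2,w)$. Their class is a simple root of this reduction. Hensel's lemma over $\calO_L[[w]]$ produces $\psi$. Since $w\in2\calO$ at each point, the uniqueness in Hensel's lemma gives $u=\psi(w)$ there.

For the second claim, include $P$ among the points. The $k$ zeros have distinct $w$-coordinates $w_i$, so $2^{\gamma(A)}A$, restricted to $u=\psi(w)$, is divisible by $\prod_i(w-w_i)$ in $\calO_L[[w]]$. Each factor has valuation at least $1$ at $P$.
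\end{proof}

\subsection{The conjugates of a cycle}\label{sec:conjugates}

Let $c\in\QQbar$ be integral at all primes above $2$, let $\alpha$ be \emph{periodic} of period $n$, and put
\[
d:=[\bbQ(c,\alpha):\bbQ],\qquad H:=1+h(c).
\]
Let $Z_j\subset\Pi$ be the set of $\Gal(\QQbar/\bbQ)$-conjugates of $(c,f_c^j(\alpha))$. Each $Z_j$ has $d$ elements, and $f$ maps $Z_j$ bijectively onto $Z_{j+1}$. The distinct sets among them are $Z_0,\ldots,Z_{e-1}$. Let $Z$ be their union, so that $|Z|=de$.

For $\theta\in\FFbar_2$, let $\kappa(\theta)$ be the number of points of $Z_0$ of class $\theta$.

\begin{lem}\label{lem:frobenius}
We have $\kappa(\theta^2)=\kappa(\theta)$, and every $Z_j$ has exactly $\kappa(\theta)$ points of class $\theta$. In particular, $Z$ meets at most $d$ classes.
\end{lem}

\begin{proof}
A Frobenius element of $\Gal(\QQbar_2/\bbQ_2)$ permutes $Z_0$ and squares classes. This gives the first claim. The bijection $f:Z_j\to Z_{j+1}$ also squares classes, so the second follows by induction.
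\end{proof}

We draw two consequences. The first is that $Z$ imposes few conditions on $V_m$, however large $e$ is.

\begin{prop}\label{prop:rank}
For all $m\ge1$ we have $\rho_Z(m)\le13\,dmH$.
\end{prop}

\begin{proof}
Put $\rho:=\rho_Z(m)\le4^m$. Choose a nonzero $\rho\times\rho$ minor $\Delta=\det(q_i(P_j))$, where the $q_i$ belong to the basis of $V_m$ and the $P_j$ belong to $Z$. Suppose that $\rho_\theta$ of the $P_j$ have class $\theta$.

By Lemma~\ref{lem:disc}, on the points of one class each $2^{3m}q_i$ is given by a power series in $w$ with integral coefficients. Divided differences of such series at points of $2\calO$ are integral. Column operations within each class therefore show that $2^{3m\rho}\Delta$ is divisible by the product of the differences $w(P_j)-w(P_{j'})$, taken over all pairs $j<j'$ of equal class. As there are at most $d$ classes,
\[
v(\Delta)\ge\sum_\theta\binom{\rho_\theta}{2}-3m\rho\ge\frac\rho2\Bigl(\frac\rho d-1\Bigr)-3m\rho.
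\]
Since $Z$ is Galois-stable, the same bound holds for every conjugate of $\Delta$. At the other places we expand the determinant and use \eqref{eq:monomial}. The product formula gives
\[
\Bigl(\frac12\Bigl(\frac\rho d-1\Bigr)-3m\Bigr)\log2\le\log\rho+m\log2+\frac32\,m\,h(c).
\]
Hence $\rho/d\le1+12m+5m\,h(c)\le13mH$.
\end{proof}

The second consequence is that a curve of small degree and height contains few of the $Z_j$, unless it is invariant under $f$.

\begin{prop}\label{prop:curve}
Let $A\in\bbZ[t,x]$ be irreducible, with $N:=\deg_xA\ge1$ and $A\nmid A\circ f$. If $A$ vanishes on $k$ of the sets $Z_0,\ldots,Z_{e-1}$, then
\[
k\le\gamma(A)+\frac{CN}{d}\bigl(\mah(A)+\log2N\bigr).
\]
\end{prop}

\begin{proof}
We may assume that $k':=k-\gamma(A)$ is positive. We show that $R:=\Res_x(A,A\circ f)$ is divisible by $2^{k'd}$. Then $\mah(R)\ge k'd\log2$, and Lemma~\ref{lem:resultant} completes the proof.

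By avoiding finitely many residues, choose $c'\in\calO$ such that $v(R(c'))$ is the valuation of the content of $R$, and such that $A(c',x)$ has nonzero reduction. For each $\theta$ with $\kappa(\theta)>0$, choose a point $(c',\xi_\theta)\in\Pi$ of class $\theta$. The $\xi_\theta$ have distinct residues.

By Lemma~\ref{lem:frobenius}, the polynomial $A$ vanishes at $k\kappa(\theta)$ points of class $\theta$, and at equally many of class $\theta^2$. Lemma~\ref{lem:disc} shows that both $A$ and $A\circ f$ have valuation at least
\[
k\kappa(\theta)-\gamma(A)\ge k'\kappa(\theta)
\]
at $(c',\xi_\theta)$. In particular, the residues of the $\xi_\theta$ are roots of the reduction of $A(c',x)$, so there are at most $N$ of them.

Extend the $\xi_\theta$ to a list of $3N$ elements of $\calO$ with distinct residues. Multiply the Sylvester matrix for $R(c')$ by the Vandermonde matrix of this list, whose determinant is a unit. The result is the matrix of values of the polynomials $x^iA$ and $x^i(A\circ f)$, at $t=c'$, on the list. Its entries are integral, and the column of $\xi_\theta$ is divisible by $2^{k'\kappa(\theta)}$. Thus $v(R(c'))\ge k'\sum_\theta\kappa(\theta)=k'd$.
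\end{proof}

\subsection{Bounds for the period and preperiod}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
To bound $e$, we may assume that $\alpha$ is periodic and that $K=\bbQ(c,\alpha)$. We use the notation of Section~\ref{sec:conjugates}. Lemma~\ref{lem:reduction} gives $e\le n\le2d$, so we may also assume that $H\le d$. Put
\[
m:=\lceil\log_2(2deH)\rceil\le3\log_2 2d.
\]
By \eqref{eq:monomial}, evaluation at $(c,f_c^j(\alpha))$ is a linear form on $V_m$ of height at most $m\log2+\frac32mh(c)$. We apply Theorem~\ref{thm:siegel} to these forms for $0\le j<e$. Since $m2^m-de\ge deH$, we obtain a nonzero $F\in V_m$ that vanishes on $Z$ and has $\log\|F\|\le\frac32m$. We may assume that its coefficients are coprime.

Let $B$ be the divisor of $F$ given by Lemma~\ref{lem:zero}. By Proposition~\ref{prop:rank},
\[
\deg_xB\le13\,dH,
\]
and $B$ vanishes on all but at most $26mH$ of the sets $Z_0,\ldots,Z_{e-1}$. Each of the remaining sets is annihilated by an irreducible factor $A$ of $B$.

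Suppose that one such factor divides $A\circ f$. Then $f_t$ maps the roots of $A$ to roots of $A$, so they are preperiodic. Lemma~\ref{lem:dynatomic} gives $2^{n-2}<2^m$, whence $e\le n\le m+1$.

Otherwise Proposition~\ref{prop:curve} applies to all of these factors. They satisfy $\mah(A)\le4m$ by \eqref{eq:mahler}, and $\deg_xA<2^m$. Also $\sum_A\gamma(A)\le\gamma(F)\le3m$. Summing over the factors, we find that
\[
e\le26mH+3m+\frac{Cm}{d}\deg_xB\le CmH.
\]
This proves the bound for $e$.

Now let $\alpha\in K$ have preperiod $\ell\ge1$, and put $\alpha_j:=f_c^j(\alpha)$. Let $\beta_0$ be the point of the cycle whose iterates $\beta_j$ satisfy $\beta_\ell=\alpha_\ell$. Then $\alpha_{\ell-1}=-\beta_{\ell-1}\ne0$. Fix any embedding of $K$ into $\QQbar_2$, and put $\delta_j:=v(\alpha_j-\beta_j)$. The reduced map is injective, so $\delta_0>0$, and therefore $\delta_0\ge1/d$. The identity
\[
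\alpha_{j+1}-\beta_{j+1}=(\alpha_j-\beta_j)(\alpha_j-\beta_j+2\beta_j)
\]
gives $\delta_{j+1}\ge\min(2\delta_j,\delta_j+1)$. Hence
\[
1+v(\beta_{\ell-1})=\delta_{\ell-1}\ge\ell-\lceil\log_2d\rceil.
\]
The average of $v(\beta_{\ell-1})$ over the embeddings is at most $h(\beta_{\ell-1})/\log2$, which is at most $1+h(c)$ by \eqref{eq:escape}. Thus $\ell\le\log_2d+h(c)+3$.
\end{proof}

\section{Parameters of large height}\label{sec:large}

Let $c$ and $s$ be as in Theorem~\ref{thm:large}. When $h(c)$ is large, we can place a preperiodic point on a curve whose height does not depend on $c$.

\begin{lem}\label{lem:runge}
Let $\alpha$ be preperiodic for $f_c$, and put $d:=[\bbQ(c,\alpha):\bbQ]$. There is an absolute constant $C$ such that, if $h(c)>C\log2sd$, then $(c,\alpha)$ is a zero of an irreducible $A\in\bbZ[t,x]$ with
\[
1\le\deg_xA\le16sd\qquad\text{and}\qquad\mah(A)\le C\log2sd.
\]
\end{lem}

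\begin{proof}
Put $m:=\lceil\log_2(8sd)\rceil$. To $F=\sum F_{a,J}\,t^a\prod_{j\in J}x_j\in V_m$ we attach the polynomial
\[
\widetilde F(z,y):=\sum F_{a,J}\,(-1)^a(4z)^{3m-2a-|J|}\prod_{j\in J}y_j.
\]
If $c=-(4z_0)^{-2}$ and $\eta_j=4z_0f_c^j(\alpha)$, then $\widetilde F(z_0,\eta)=(4z_0)^{3m}F(c,\alpha)$.

Call an embedding of $\bbQ(c,\alpha)$ into $\QQbar_p$ \emph{large} if $p=\infty$ and $|c|\ge16$, or if $p<\infty$ and $|c|>1$. There are at most $sd$ large embeddings, and none has $p=2$. For each of them, choose $z_0$ as above and take $\epsilon$ from Lemma~\ref{lem:cusp} with $T=5m$. We impose the condition
\begin{equation}\label{eq:vanish}
\widetilde F\bigl(z,y^\epsilon(z)\bigr)\equiv0\pmod{z^{4m}}.
\end{equation}
In total these are at most $4msd\le\frac12m2^m$ linear equations for $F$. Their coefficients are integers, of size at most $2^m16^{4m}$ by Cauchy's estimate. Theorem~\ref{thm:siegel} gives a nonzero solution with $\|F\|\le C^m$.

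Consider a large complex embedding. By \eqref{eq:vanish} and the Schwarz lemma on $|z|\le1/16$, we have $|\widetilde F(z_0,y^\epsilon(z_0))|\le C^m|z_0|^{4m}$. By Lemma~\ref{lem:cusp}, replacing $y_j^\epsilon(z_0)$ by $\eta_j$ for $j<m$ changes the value by at most $C^m|z_0|^{4m}$. It follows that
\[
|F(c,\alpha)|\le C^m\max(1,|c|)^{-m/2}.
\]
This also holds at the other complex embeddings, by \eqref{eq:monomial}. At a large nonarchimedean embedding the same argument gives the bound without the factor $C^m$, because all the series have integer coefficients. At the remaining embeddings $|F(c,\alpha)|\le1$.

If $F(c,\alpha)\ne0$, the product formula now gives $mh(c)/2\le m\log C$, contrary to the hypothesis. So an irreducible factor $A$ of $F$ vanishes at $(c,\alpha)$. It has $\deg_xA<2^m\le16sd$, and $\mah(A)\le Cm$ by \eqref{eq:mahler}. If $A$ did not involve $x$, we would have $h(c)\le\mah(A)$, which the hypothesis also excludes.
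\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
For each point $\beta$ in the orbit of $\alpha$, put $d_\beta:=[\bbQ(c,\beta):\bbQ]\le d$, and let $A_\beta$ be a polynomial given by Lemma~\ref{lem:runge}. Write $\beta':=f_c(\beta)$. We claim that $A_\beta$ divides $A_{\beta'}\circ f$.

Suppose not. Since $d_{\beta'}\le d_\beta$, Lemma~\ref{lem:resultant} shows that $R:=\Res_x(A_\beta,A_{\beta'}\circ f)$ is nonzero, with
\[
\mah(R)\le Csd_\beta\log2sd.
\]
At $t=c$, both polynomials vanish at the $k:=[\bbQ(c,\beta):\bbQ(c)]$ conjugates of $\beta$ over $\bbQ(c)$. We have $k\le\deg_xA_\beta$, because $A_\beta(c,x)$ is not identically zero. So the Sylvester matrix has corank at least $k$ at $t=c$, and $R$ is divisible by the $k$th power of the minimal polynomial of $c$. This gives $\mah(R)\ge d_\beta h(c)$, which contradicts the hypothesis once its constant is large enough.

The claim shows that $f_t$ maps the finite set of roots of the polynomials $A_\beta$ into itself. The roots of $A_\alpha$ are therefore preperiodic, and Lemma~\ref{lem:dynatomic} gives $2^{\ell+n-2}\le16sd$.
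\end{proof}

\begin{cor}\label{cor:S}
Let $[K:\bbQ]=d$, and let $c\in K$ have an odd denominator divisible by fewer than $s$ rational primes. Then every preperiodic point of $f_c$ in $K$ satisfies
\[
\ell\le Cs\log2sd\qquad\text{and}\qquad e\le Cs(\log2sd)^2.
\]
\end{cor}

\begin{proof}
If Theorem~\ref{thm:large} applies, then $\ell+e\le\ell+n\le\log_2(sd)+6$. Otherwise $h(c)\le Cs\log2sd$, and we apply Theorem~\ref{thm:small}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:main}]
The bounds for $\ell$ and $e$ are the case $s=1$ of Corollary~\ref{cor:S}. Let $K_2:=\bbQ(c,\beta)$ for a point $\beta$ of the cycle, and let $K_1$ be the fixed field of the automorphism $\beta\mapsto f_c^e(\beta)$. Then $K_2/K_1$ is cyclic of degree $r=n/e$. Under either hypothesis of Corollary~\ref{cor:main}, we have $r=1$.
\end{proof}

\section{Portraits realized infinitely often by integral parameters}\label{sec:portraits}

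We use two facts from \cite{DG}. First, for all but finitely many $c$ of degree at most $d$, every portrait $G(f_c,K)$ is generic quadratic \cite[Lemma 2.4]{DG}. Second, a proper inclusion $\calP\subsetneq\calP'$ of generic quadratic portraits induces a morphism $X_1(\calP')\to X_1(\calP)$ over $\bbQ$ of degree at least $2$ \cite[Proposition 2.7]{DG}.

\begin{proof}[Proof of Theorem~\ref{thm:portraits}]
Assume (a). Then $\calP$ is generic quadratic, and $X:=X_1(\calP)$ has infinitely many points $P$ of degree at most $d$ with $c(P)$ an algebraic integer. Suppose that $\nu(\calP)>2d$. By Lemma~\ref{lem:poles}, the function $c$ has more than $d$ poles, all rational. For each pole $Q$, choose a nonconstant $\phi_Q\in\bbQ(X)$ with no other pole, scaled to be integral over $\bbZ[c]$. Choose also disjoint neighborhoods of the poles in $X(\bbC)$.

The conjugates of a given point $P$ all miss the neighborhood of some $Q$. So $\phi_Q(P)$ is an algebraic integer of degree at most $d$ whose conjugates are bounded independently of $P$. This leaves finitely many possibilities for $P$, a contradiction.

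Now assume (b); we follow the proof of \cite[Proposition 6.1]{DG}. Let $\xi$ be the coordinate of a vertex. By Lemma~\ref{lem:poles}, it has degree $\nu(\calP)/2\le d$ on $X$. There are finitely many minimal proper extensions $\calP\subsetneq\calP_i$ among generic quadratic portraits in which any new cycle has length at most $2d$. Let $\pi_i:X_1(\calP_i)\to X$ be the corresponding morphisms.

By Hilbert's irreducibility theorem, there are infinitely many $a\in\bbZ$ over which the fibers of $\xi$ and of all the maps $\xi\circ\pi_i$ are reduced and irreducible. Take $P\in\xi^{-1}(a)$ and put $K:=\bbQ(P)$. Then $[K:\bbQ]=\nu(\calP)/2$, and $P$ has no $K$-rational lift under any $\pi_i$. The parameter $c:=c(P)$ is an algebraic integer, since $x_{\ell+n}-x_\ell$ is monic in $t$.

For all but finitely many such $a$, the portrait $G(f_c,K)$ is generic quadratic and contains $\calP$. Its cycles have length at most $2d$ by Lemma~\ref{lem:reduction}. If it were larger than $\calP$, it would contain one of the extensions $\calP_i$, and $P$ would lift. Hence $G(f_c,K)\cong\calP$. These points $P$ give infinitely many values of $c$.
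\end{proof}

We end with the two improvements that our method does not give.

\begin{ques}
Can $(\log2d)^2$ be replaced by $\log2d$ in Theorem~\ref{thm:main}? For an algebraic integer $c$ of degree $d$, is the number of cycles of $f_c$ in $\bbQ(c)$ bounded by a constant times a power of $\log2d$?
\end{ques}

By Theorems~\ref{thm:small} and~\ref{thm:large}, a negative answer to the first question would require parameters whose heights tend to infinity while remaining $O(\log d)$.

\begin{thebibliography}{99}

\bibitem{Baker} M. Baker, \emph{A lower bound for average values of dynamical Green's functions}, Math. Res. Lett. \textbf{13} (2006), 245--257.

\bibitem{Benedetto} R. L. Benedetto, \emph{Preperiodic points of polynomials over global fields}, J. Reine Angew. Math. \textbf{608} (2007), 123--153.

\bibitem{BP} Yu. Bilu and P. Parent, \emph{Runge's method and modular curves}, arXiv:0907.3306.

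\bibitem{Bombieri} E. Bombieri, \emph{On Weil's ``th\'eor\`eme de d\'ecomposition''}, Amer. J. Math. \textbf{105} (1983), 295--308.

\bibitem{BG} E. Bombieri and W. Gubler, \emph{Heights in Diophantine geometry}, Cambridge University Press, 2006.

\bibitem{Bousch} T. Bousch, \emph{Sur quelques probl\`emes de dynamique holomorphe}, Ph.D. thesis, Universit\'e de Paris-Sud, 1992.

\bibitem{Dobrowolski} E. Dobrowolski, \emph{On a question of Lehmer and the number of irreducible factors of a polynomial}, Acta Arith. \textbf{34} (1979), 391--401.

\bibitem{Doyle} J. R. Doyle, \emph{Dynamical modular curves for quadratic polynomial maps}, Trans. Amer. Math. Soc. \textbf{371} (2019), 5655--5685.

\bibitem{DG} J. R. Doyle and A. Galarraga, \emph{Cubic points on dynamical modular curves}, arXiv preprint, November 2025.

\bibitem{DK} J. R. Doyle and D. Krumm, \emph{Quadratic points on dynamical modular curves}, arXiv:2301.00510.

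\bibitem{DP} J. R. Doyle and B. Poonen, \emph{Gonality of dynatomic curves and strong uniform boundedness of preperiodic points}, Compos. Math. \textbf{156} (2020), 733--743.

\bibitem{Faber} X. Faber, \emph{Benedetto's trick and existence of rational preperiodic structures for quadratic polynomials}, Proc. Amer. Math. Soc. \textbf{143} (2015), 685--694.

\bibitem{HB} D. R. Heath-Brown, \emph{The density of rational points on curves and surfaces}, Ann. of Math. (2) \textbf{155} (2002), 553--595.

\bibitem{HS} M. Hindry and J. H. Silverman, \emph{Sur le nombre de points de torsion rationnels sur une courbe elliptique}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{329} (1999), 97--100.

\bibitem{JX} Z. Ji and J. Xie, \emph{Genus and gonality of small curves, dynamical uniform boundedness, and bifurcation}, arXiv:2607.12561.

\bibitem{Levin} A. Levin, \emph{Rational preimages in families of dynamical systems}, arXiv:1109.6076.

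\bibitem{Looper} N. R. Looper, \emph{The uniform boundedness and dynamical Lang conjectures for polynomials}, arXiv preprint, 2021.

\bibitem{Morton} P. Morton, \emph{On certain algebraic curves related to polynomial maps}, Compositio Math. \textbf{103} (1996), 319--350.

\bibitem{MS} P. Morton and J. H. Silverman, \emph{Rational periodic points of rational functions}, Internat. Math. Res. Notices (1994), no.~2, 97--110.

\bibitem{Zhang} R. Zhang, \emph{Dynamical uniform boundedness for unicritical polynomials}, arXiv:2609.13431.

\end{thebibliography}

\end{document}
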